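\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}
\setlist[enumerate]{label=$(\arabic*)$}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Dow}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[The sharp fractional Sylvester--Gallai theorem]
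{The sharp fractional Sylvester--Gallai theorem in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $d$ is sufficiently large, then every set of $n$ points spanning $\PP^d(\C)$ has a point on at least
\[
\frac{(d-1)(d-2)}{d(d+1)}\,n
\]
ordinary lines, and that the extremal sets are Dowling configurations. This determines the largest dimension of a $\delta$-Sylvester--Gallai configuration for all small $\delta$. In the same dimensions we find the optimal lower bound for the number of ordinary lines of a nonconcentrated set, which Kroeker and Lund left open, and we obtain the sharp real analogues. The proofs rest on a rigidity theorem for configurations near equality in the Miyaoka--Yau inequality for hyperplane arrangements.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History and main results}

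Let $P$ be a set of $n$ points spanning a projective space $\PP^d$. A line is \emph{ordinary} if it contains exactly two points of $P$. We write $t_2(P)$ for the number of ordinary lines, and $\ord(x)$ for the number of those through $x\in P$. The Sylvester--Gallai theorem says that $t_2(P)>0$ over $\R$ when $d\ge2$. Over $\C$ this fails in the plane. Kelly \cite{Kel86} showed that it holds for $d\ge3$, using the inequality that Hirzebruch \cite{Hir83} had derived from the Miyaoka--Yau inequality.

Barak, Dvir, Wigderson and Yehudayoff \cite{BDWY13} began the study of a fractional version. For $0<\delta<1$, call $P$ a \emph{$\delta$-Sylvester--Gallai configuration} if each of its points is joined to at least $\delta(n-1)$ others by lines that are not ordinary. The problem is to find the largest possible $d$. They proved $d=O(1/\delta^2)$. This was improved to $12/\delta$ in \cite{DSW14}, and to about $4/\delta$ in \cite{DGOS18}. Lower bounds for $t_2(P)$ in complex space were first obtained in \cite{BDSW19}.

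The strongest bounds of this kind in general dimension are stated by Kroeker and Lund \cite[Theorem 1.3 and Corollary 1.1]{KL26}. Say that $P$ is \emph{semistable}, or \emph{nonconcentrated}, if every $j$-dimensional projective subspace contains at most $\frac{j+1}{d+1}n$ of its points. Then
\begin{equation}\label{eq-known}
\max_{x\in P}\ord(x)\ge\frac{d-3}{d+1}\,n+3,
\qquad
t_2(P)\ge\frac{d-3}{2(d+1)}\,n^2+\frac32\,n,
\end{equation}
where the second inequality assumes semistability. It follows from the Miyaoka--Yau inequality of de Borbon and Panov \cite{dBP24,dBP26} for the dual hyperplane arrangement.

Equality holds in \eqref{eq-known} for some small reflection arrangements. For large $n$, the best known examples are the jointless \emph{Dowling configurations}
\[
\Dow_d(m):=\{[e_i-\zeta e_j]\mid 0\le i<j\le d,\ \zeta^m=1\},
\]
where $e_0,\dots,e_d$ is a basis. For $m\ge3$ they have more ordinary lines than the leading term in \eqref{eq-known}, by $n^2/(d(d+1))$. The optimal coefficient of $n^2$ in a fixed dimension is left open in \cite[Subsections 1.1 and 3.2]{KL26}. We show that in every sufficiently large dimension the Dowling configurations give the optimal constant in both problems. Our inequalities hold for all $n$ and have no error term.

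\begin{thm}\label{thm-degree}
There is an absolute constant $d_0$ with the following property. Let $d\ge d_0$, and let $P$ be a set of $n$ points spanning $\PP^d(\K)$.
\begin{enumerate}
\item If $\K=\C$, then
\[
\max_{x\in P}\ord(x)\ge\frac{(d-1)(d-2)}{d(d+1)}\,n.
\]
Equality holds if and only if $P$ is projectively equivalent to $\Dow_d(m)$ for some $m\ge3$.
\item If $\K=\R$, then
\[
\max_{x\in P}\ord(x)\ge\frac{d^2-3d+3}{d(d+1)}\,n.
\]
Equality holds if and only if $P$ is projectively equivalent to $\Dow_d(2)$.
\end{enumerate}
\end{thm}

This solves the complex fractional Sylvester--Gallai problem for all sufficiently small $\delta$.

\begin{cor}\label{cor-SG}
For $d\ge d_0$, there exists a $\delta$-Sylvester--Gallai configuration spanning $\PP^d(\C)$ if and only if
\[
\delta<\frac{4d-2}{d(d+1)}.
\]
\end{cor}

Our second theorem concerns the total number of ordinary lines.

\begin{thm}\label{thm-count}
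Let $d\ge d_0$, and let $P\subset\PP^d(\K)$ be a semistable set of $n$ points. Then
\[
t_2(P)\ge\frac{(d-1)(d-2)}{2d(d+1)}\,n^2\ \text{ if }\K=\C,
\qquad
t_2(P)\ge\frac{d^2-3d+3}{2d(d+1)}\,n^2\ \text{ if }\K=\R.
\]
The equality cases are those of Theorem \ref{thm-degree}.
\end{thm}

Some restriction on $d$ is necessary, because the root system $E_8$ violates both theorems for $d=7$ (Lemma \ref{lem-E8}). The value of $d_0$ given by our proof is very large, and we have not computed it. For $d<d_0$ we show that the leading coefficients in \eqref{eq-known} are not optimal (Remark \ref{rem-small}), but we do not determine the optimal ones. In particular, for $d=3$ the asymptotic coefficient for $t_2$ remains between the values $1/40$ and $1/12$ of \cite{KL26}.

\subsection{Strategy of the proof}

Both theorems follow from one inequality. From now on $\K$ is $\C$ or $\R$, and
\[
\kappa:=2\ \text{ if }\K=\C,\qquad \kappa:=3\ \text{ if }\K=\R.
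\]
Let $P\subset\PP(V)$ be a set of $n$ points, where $V$ is a finite-dimensional $\K$-vector space. Put $\nu(x):=n-\ord(x)$. This counts $x$ itself and the points joined to $x$ by a line that is not ordinary.

Let $F\subsetneq V$ be a subspace such that $Q:=P\setminus\PP(F)$ is nonempty. Set $r:=\dim V/F$ and $\theta:=r/|Q|$. We call $P$ \emph{semistable modulo $F$} if
\[
\theta\,|Q\cap\PP(W)|\le\dim W/F\quad\text{for every subspace }W\supset F.
\]
In this case we define the \emph{defect}
\[
\Delta:=4-\frac{\theta}{|Q|}\sum_{x\in Q}\nu(x).
\]
The bounds \eqref{eq-known} come from the inequality $\Delta\ge3\theta$, whose right-hand side tends to zero as $|Q|$ grows. We prove a lower bound that does not depend on $|Q|$.

\begin{thm}\label{thm-defect}
There is an absolute constant $c>0$ with the following property. If $P$ is semistable modulo $F$ and $\Delta\le c$, then $r\ge4$ and
\[
\Delta\ge\frac{\kappa}{r-1}.
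\]
If equality holds and $F=0$, then $P$ is projectively equivalent to $\Dow_{r-1}(m)$, where $m\ge3$ if $\K=\C$ and $m=2$ if $\K=\R$.
\end{thm}

We start with the method of \cite{dBP26,KL26}. A balanced Hermitian metric, as in Barthe's theorem \cite{Bar98}, expresses the defect as a sum of nonnegative contributions of lines. Passing to a quotient $V/F$ is also done in \cite{KL26}. When the defect is small, most pairs of points make an angle close to $60^\circ$ or $90^\circ$.

Exact systems of real lines with these angles were classified by Cameron, Goethals, Seidel and Shult \cite{CGSS76}. We prove an approximate counterpart, in which the neighbours of a point behave like the equiangular lines with angle $\arccos(1/3)$ studied by Lemmens and Seidel \cite{LS73}. It produces nearly orthogonal axes such that most points are close to a line joining two axes.

Two difficulties remain. First, $n$ is unbounded, so an estimate on angles says nothing about collinearity inside a cluster of nearby points. We therefore move the axes until the points lie \emph{exactly} on the joining lines. This is done by repeated averaging, in the manner of Kazhdan's correction of approximate representations \cite{Kaz82}. Second, the axes are only pairwise nearly orthogonal, so there could be more than $r$ of them. We exclude this by comparing two Gram operators. The lines joining the axes then contribute at least $\kappa/(r-1)$ to the defect, up to a loss that the discarded points more than repay.

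Section \ref{sec-pre} introduces balanced metrics and the defect of a line. Section \ref{sec-approx} constructs the approximate axes. In Section \ref{sec-exact} we make them exact and prove Theorem \ref{thm-defect}. Theorems \ref{thm-degree} and \ref{thm-count} are deduced in Section \ref{sec-main}.

\section{Preliminary results}\label{sec-pre}

\subsection{Notation and conventions}

Until the end of Section \ref{sec-exact}, the set $P$ is semistable modulo $F$, and $Q,r,\theta$ are as above. Let $\mu$ be $\theta$ times the counting measure on $Q$, so that $\mu(Q)=r$. Over $\R$, a Hermitian form means a symmetric bilinear form. We write $xx^*$ for the operator $v\mapsto\ip vx x$.

We use a small parameter $\eps>0$, which will eventually be an absolute constant. Every assertion involving $\eps$ is made for sufficiently small $\eps$. Constants in $O(\cdot)$ are absolute. The symbol $o(1)$ denotes a scalar, vector or operator whose norm is bounded by a function of $\eps$ \emph{alone} that tends to zero with $\eps$. In particular, it is uniform in $P$, $F$ and $r$. ``Almost all'' means outside a set of measure $o(1)$.

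\subsection{Balanced metrics}

The next lemma is a form of Barthe's theorem; see also \cite[Lemma 2.1]{KL26}. We recall the standard argument, which works over both fields.

\begin{lem}\label{lem-balanced}
For every $\eta>0$ there is a Hermitian inner product on $V/F$ such that, if each $x\in Q$ is represented by a unit vector, then
\[
S:=\int_Q xx^*\,d\mu\quad\text{satisfies}\quad\|S-\id\|\le\eta.
\]
\end{lem}

\begin{proof}
By semistability, every subset $A\subset Q$ has rank at least $\theta|A|$ in $V/F$, and $\theta|Q|=r$. By Edmonds' description of the matroid base polytope \cite{Edm70}, these conditions say that the constant function $\theta$ is a convex combination of indicator functions of bases of $V/F$ contained in $Q$. Fix representing vectors. Hadamard's inequality, applied to each basis, shows that
\[
h\longmapsto\int_Q\log h(x,x)\,d\mu-\log\det h
\]
is bounded below on the space of inner products $h$. This space is complete for its invariant Riemannian metric, so the gradient takes arbitrarily small values. The gradient at $h$ is $S-\id$.
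\end{proof}

We fix such an inner product with $\eta\le\eps$, and regard it also as a semidefinite form on $V$ with kernel $F$. Each $x\in Q$ is identified with a vector in $V$ with $|x|=1$. For every unit vector $b$ we have
\begin{equation}\label{eq-isotropy}
\int_Q|\ip yb|^2\,d\mu(y)=1+O(\eps).
\end{equation}

\subsection{The defect of a line}

Let $\mathcal L$ be the set of lines containing at least two points of $Q$. For any line $L$ put $s_L:=|L\cap Q|$. For $L\in\mathcal L$, put $\nu_L:=0$ if $L$ is ordinary and $\nu_L:=s_L(|L\cap P|-1)$ otherwise. Define
\[
\sigma_L:=4\sum_{\substack{x,y\in L\cap Q\\ x\ne y}}|\ip xy|^2-\nu_L,
\qquad
\sigma(x):=\theta\Big(3+\sum_{L\in\mathcal L,\ L\ni x}\frac{\sigma_L}{s_L}\Big),
\]
where the first sum runs over ordered pairs. We set $\sigma_L:=0$ if $s_L=1$.

A line through a point of $Q$ meets $\PP(F)$ at most once. Hence $\sum_{x\in Q}\nu(x)=|Q|+\sum_{L\in\mathcal L}\nu_L$, and
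\begin{equation}\label{eq-total}
\int_Q\sigma\,d\mu=4\tr S^2-\theta^2\sum_{x\in Q}\nu(x)\le r(\Delta+4\eta).
\end{equation}

Suppose that $L$ is disjoint from $\PP(F)$, and let $\Pi_L$ be the orthogonal projection of $V/F$ onto the corresponding plane. For $U\subset L\cap Q$, let $D(U)$ be the Hilbert--Schmidt norm of $\sum_{x\in U}(xx^*-\frac12\Pi_L)$. Thus
\begin{equation}\label{eq-D}
D(U)^2=\sum_{x,y\in U}|\ip xy|^2-\frac{|U|^2}{2}.
\end{equation}
We call $L$ a \emph{triple line} if it is disjoint from $\PP(F)$ and $s_L=3$.

\begin{lem}\label{lem-line}
Let $L\in\mathcal L$ and $s=s_L$.
\begin{enumerate}
\item If $L$ is disjoint from $\PP(F)$ and $L\cap Q=\{x,y\}$, then $\sigma_L=8|\ip xy|^2$.
\item If $L$ is disjoint from $\PP(F)$ and $s\ge3$, then $\sigma_L=s(s-3)+4D(L\cap Q)^2$.
\item If $L$ meets $\PP(F)$ or $s\ge4$, then $\sigma_L\ge s^2/4$.
\item Let $L$ be a triple line with points $x,y,z$. After multiplying $y$ and $z$ by scalars of modulus one, each of
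\[
x-y-z,\qquad \ip yx-\tfrac12,\qquad \ip zx-\tfrac12
\]
is $O(\sqrt{\sigma_L})$.
\end{enumerate}
In particular, $\sigma_L\ge0$.
\end{lem}

\begin{proof}
Part (1) is the definition, and (2) follows from \eqref{eq-D}. If $L$ meets $\PP(F)$, then its points in $Q$ are parallel modulo $F$, so $\sigma_L\ge4s(s-1)-s^2\ge s^2$. Together with (2), this gives (3).

For (4) we may assume that $\sigma_L$ is small. By (2), the Gram matrix of $x,y,z$ has eigenvalues $0$ and $\frac32\pm\tau$, where $8\tau^2=\sigma_L$. It therefore equals $\frac32(\id-uu^*)+O(\tau)$, where $u$ is a unit vector in its kernel. The diagonal entries give $|u_i|^2=\frac13+O(\tau)$. After a change of phases, $u=(1,-1,-1)/\sqrt3+O(\tau)$, and (4) follows.
\end{proof}

\begin{lem}\label{lem-class}
Let $L$ be a line disjoint from $\PP(F)$, and let $U\subset L\cap Q$ have $m\ge1$ elements. Then
\[
m\Big(3+\frac{\sigma_L}{s_L}\Big)\ge m^2+D(U)^2.
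\]
\end{lem}

\begin{proof}
Put $s=s_L$ and $D=D(L\cap Q)$. Each operator $xx^*-\frac12\Pi_L$ has Hilbert--Schmidt norm $1/\sqrt2$. Hence
\[
D(U)^2\le\frac{m^2}2,\qquad D(U)^2\le\Big(D+\frac{s-m}{\sqrt2}\Big)^2\le2D^2+(s-m)^2.
\]
If $s\le2$, the left-hand side of the assertion is at least $3m\ge\frac32m^2$. If $s\ge3$, it equals $ms+4mD^2/s$. This is at least $2m^2$ when $s\ge2m$, and at least $m^2+(s-m)^2+2D^2$ when $s<2m$.
\end{proof}

\section{Approximate axes}\label{sec-approx}

In this section we show that, after a controlled deletion, every point of small defect is close to a line joining two of a family of nearly orthogonal vectors.

\subsection{Tight lines}

\begin{defn}
A triple line $L$ is \emph{tight} if $\sigma_L\le\eps^2$. For $x\in Q$, let $N(x)$ be the set of points $y\in Q\setminus\{x\}$ such that the line $xy$ is tight. For $y\in N(x)$, we denote the third point of this line by $x*y$.
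\end{defn}

The map $y\mapsto x*y$ is a measure-preserving involution of $N(x)$. By Lemma \ref{lem-line} (4), we have $|\ip xy|=\frac12+O(\eps)$ for $y\in N(x)$. Thus \eqref{eq-isotropy} gives $\mu(N(x))\le5$ for every $x\in Q$. Define
\[
Q^0:=\{x\in Q\mid\sigma(x)\le\eps^5\},\qquad
Q^{l+1}:=\{x\in Q^l\mid\mu(N(x)\setminus Q^l)\le\eps\}.
\]
Double counting gives $\eps\,\mu(Q^l\setminus Q^{l+1})\le5\mu(Q\setminus Q^l)$, and hence
\begin{equation}\label{eq-levels}
\mu(Q\setminus Q^l)\le(6/\eps)^l\,\mu(Q\setminus Q^0).
\end{equation}

Let $L\in\mathcal L$ be a line through $x$ that is not tight. By Lemma \ref{lem-line}, the sum of $|\ip xy|^2$ over the other points $y\in L\cap Q$ is at most $6\eps^{-2}\sigma_L/s_L$. Adding the term $y=x$, we obtain
\begin{equation}\label{eq-nonneighbours}
\int_{Q\setminus N(x)}|\ip xy|^2\,d\mu(y)\le6\eps^{-2}\sigma(x)\le6\eps^3\qquad(x\in Q^0).
\end{equation}
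This has two consequences for $x\in Q^0$. First, $\mu(N(x))=4+O(\eps)$ by \eqref{eq-isotropy}. Second, for all $y$ outside a set of measure at most $6\eps$, the number $|\ip xy|$ is within $O(\eps)$ of $0$ or $\frac12$.

\subsection{The neighbours of a point}

\begin{prop}\label{prop-local}
For every $x\in Q^1$ there are unit vectors $a_x^+,a_x^-$ and disjoint sets $N_x^+,N_x^-\subset N(x)$ with the following properties.
\begin{enumerate}
\item $x=(a_x^++a_x^-)/\sqrt2+o(1)$ and $\ip{a_x^+}{a_x^-}=o(1)$.
\item The map $y\mapsto x*y$ exchanges $N_x^+$ and $N_x^-$, and $\mu(N_x^\pm)=2+o(1)$.
\item If $y\in N_x^\pm$, then $\sqrt2\,|\ip y{a_x^\pm}|=1+o(1)$ and $\ip y{a_x^\mp}=o(1)$.
\item For every unit vector $b$,
\[
\int_{N_x^\pm}\big(\sqrt2\,|\ip yb|-|\ip{a_x^\pm}b|\big)^2d\mu(y)=o(1).
\]
\end{enumerate}
\end{prop}

\begin{proof}
We work in $V/F$. Normalize each $y\in N(x)$ so that $\ip yx>0$, and put $u_y:=y-x*y$. Then $|u_y|\le2$ and $u_{x*y}=-u_y$. By Lemma \ref{lem-line} (4),
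\[
y=\tfrac12(x+u_y)+O(\eps),\qquad\ip{u_y}x=O(\eps).
\]
For $y,z\in N(x)$ it follows that
\[
4\ip yz=1+\ip{u_y}{u_z}+O(\eps),\qquad4\ip y{x*z}=1-\ip{u_y}{u_z}+O(\eps).
\]
Choose $y$ and $z$ independently and uniformly in $N(x)$. Since $x\in Q^1$, we have $y\in Q^0$ with probability $1-O(\eps)$. By the second consequence of \eqref{eq-nonneighbours}, both numbers $|1\pm\ip{u_y}{u_z}|$ are within $O(\eps)$ of $\{0,2\}$ with probability $1-O(\eps)$. On this event,
\begin{equation}\label{eq-values}
\ip{u_y}{u_z}\in\{\pm1,\ \pm\sqrt{-3}\}+O(\eps).
\end{equation}

Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $T:=\mathbb E[u_yu_y^*]$. Then
\begin{equation}\label{eq-traces}
\sum_j\lambda_j\le4,\qquad\sum_j\lambda_j^2=\mathbb E|\ip{u_y}{u_z}|^2\ge1-O(\eps).
\end{equation}

\begin{claim}\label{claim-rankone}
We have $\lambda_1=1+o(1)$ and $\lambda_2=o(1)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-rankone}]
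Fix a small $\gamma>0$. Let $\Pi$ be the spectral projection of $T$ for the eigenvalues greater than $\gamma$. Its rank is at most $4/\gamma$. We can therefore partition $N(x)$ into at most $K=K(\gamma)$ parts, on each of which $\Pi u_y$ varies by at most $\gamma$. The parts of probability less than $\gamma/K$ have total probability at most $\gamma$.

Let $\bar u$ be the mean of $u_y$ on one of the other parts. Then $|\bar u|^2$ is the mean of $\operatorname{Re}\ip{u_y}{u_z}$ over pairs in that part. By \eqref{eq-values}, it is at most $1+O(\eps K^2/\gamma^2)$. If $\eps$ is small in terms of $\gamma$, we get $|\Pi u_y|\le1+2\gamma$ on that part. Consequently
\[
\sum_{\lambda_j>\gamma}\lambda_j=\mathbb E|\Pi u_y|^2\le1+O(\gamma).
\]
On the other hand, \eqref{eq-traces} gives
\[
\lambda_1\sum_{\lambda_j>\gamma}\lambda_j\ge\sum_j\lambda_j^2-4\gamma\ge1-O(\gamma).
\]
Hence $\lambda_1=1+O(\gamma)$ and $\lambda_2=O(\gamma)$. The required smallness of $\eps$ depends only on $\gamma$, which proves the claim.
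\end{proof}

Let $v$ be a unit eigenvector for $\lambda_1$, and put $f(y):=\ip{u_y}v$. Since $\lambda_1v=\mathbb E[\overline{f(y)}u_y]$, we have $\ip vx=o(1)$. By the claim,
\[
\mathbb E\big|\ip{u_y}{u_z}-f(y)\overline{f(z)}\big|^2=\sum_{j\ge2}\lambda_j^2=o(1),
\qquad
\mathbb E|\ip{u_y}{u_z}|^2=1+o(1).
\]
The second equality shows that the values $\pm\sqrt{-3}$ in \eqref{eq-values} occur with probability $o(1)$. By the first, we can fix $z$ such that $f(y)\overline{f(z)}=\pm1+o(1)$ for almost all $y$. Taking the mean square over $y$ gives $|f(z)|=1+o(1)$. We change the phase of $v$ so that $f(z)>0$. Then $f(y)=\pm1+o(1)$ for almost all $y$.

Let $N_x^\pm$ be the set where $|f\mp1|\le\beta$, with $\beta=o(1)$ chosen so that the two sets cover almost all of $N(x)$. Since $f(x*y)=-f(y)$, property (2) holds. Put $a_x^\pm:=(x\pm v)/|x\pm v|$, which gives (1). For $y\in N_x^\pm$ we have
\[
\sqrt2\,y=a_x^\pm+\tfrac1{\sqrt2}\big(u_y-f(y)v\big)+o(1).
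\]
The vector $u_y-f(y)v$ is orthogonal to $v$ and has inner product $o(1)$ with $x$. This gives (3). For every unit vector $b$ we have $\mathbb E|\ip{u_y-f(y)v}b|^2\le\lambda_2$, which gives (4).
\end{proof}

\subsection{A common system of axes}

\begin{prop}\label{prop-axes}
There are a subset $R\subset Q^0$, a finite family of unit vectors $(a_i)_{i\in I}$, and a two-element set $\supp(x)\subset I$ for each $x\in R$, with the following properties. Write $R_i:=\{x\in R\mid i\in\supp(x)\}$, and $R_{ij}:=R_i\cap R_j$ for $i\ne j$.
\begin{enumerate}
\item $\mu(Q\setminus R)\le(6/\eps)^4\mu(Q\setminus Q^0)$.
\item $\ip{a_i}{a_j}=o(1)$ for $i\ne j$. Every $x\in R_{ij}$ has the form $\xi a_i+\xi'a_j+o(1)$ with $|\xi|=|\xi'|=1/\sqrt2$.
\item $\mu(R_i)=2+o(1)$ for all $i\in I$, and $\mu(R_{ij})=o(1)$ for all $i\ne j$.
\item For every $x\in R_{ij}$ there is a set $M_{x,i}\subset R_i\cap N(x)$ of measure $2+o(1)$ such that, if $y\in M_{x,i}$ and $\supp(y)=\{i,k\}$, then $k\ne j$ and $x*y\in R_{jk}$.
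\end{enumerate}
\end{prop}

\begin{proof}
Let $(a,A)$ and $(b,B)$ be any two of the pairs $(a_x^\pm,N_x^\pm)$ with $x\in Q^1$. By Proposition \ref{prop-local} (2) and (3), the set $B$ contributes $1+o(1)$ to the integral \eqref{eq-isotropy}. Therefore
\begin{equation}\label{eq-indicator}
\int_Q\big(\sqrt2\,|\ip yb|-1_B(y)\big)^2d\mu(y)=o(1).
\end{equation}
Combining this with Proposition \ref{prop-local} (4) for $(a,A)$, we obtain
\[
\int_A\big(|\ip ab|-1_B\big)^2d\mu=o(1).
\]
So either $|\ip ab|=1+o(1)$, or $\ip ab=o(1)$ and $\mu(A\cap B)=o(1)$. In particular, $|\ip ab|>\frac12$ is an equivalence relation on the vectors $a_x^\pm$. Choose representatives $a_i$, $i\in I_0$, of its classes.

For $x\in Q^1$, let $\supp(x)$ consist of the two distinct classes of $a_x^+$ and $a_x^-$. Then (2) holds on all of $Q^1$. Put
\[
Z_i:=\{x\in Q^1\mid i\in\supp(x)\},\qquad p_{ik}:=\mu(Z_i\cap Z_k)\ \ (k\ne i),\qquad p_{ii}:=0.
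\]
For $y\in Q^1$ we have $\sqrt2\,|\ip y{a_i}|=1_{Z_i}(y)+o(1)$. If $a_x^\pm$ belongs to the class $i$, then Proposition \ref{prop-local} (3) and \eqref{eq-indicator} give
\begin{equation}\label{eq-star}
N_x^\pm\cap Q^1\subset Z_i,\qquad\mu(Z_i\setminus N_x^\pm)=o(1).
\end{equation}
It follows that $p_{ik}=o(1)$ for all $i,k$.

Now let $x\in Q^2$, with $a_x^+$ in the class $i$ and $a_x^-$ in the class $j$. By \eqref{eq-star}, the sets $N_x^+$ and $N_x^-$ agree with $Z_i$ and $Z_j$ up to measure $o(1)$. For almost all $y\in N_x^+$, both $y$ and $x*y$ lie in $Q^1$. For such $y$, write $\supp(y)=\{i,k\}$. Then $k\ne j$ by Proposition \ref{prop-local} (3). Up to phases $x*y=x-y+o(1)$, so $\supp(x*y)=\{j,k\}$. As $y\mapsto x*y$ preserves measure, we conclude that
\begin{equation}\label{eq-profiles}
\sum_{k\in I_0}|p_{ik}-p_{jk}|=o(1)\quad\text{if }\{i,j\}=\supp(x)\text{ for some }x\in Q^2.
\end{equation}

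Let $I$ be the set of $k\in I_0$ for which there are $x\in Q^4$, $i\in\supp(x)$ and $x'\in Q^3$ with $\supp(x')=\{i,k\}$. Define
\[
R:=\{y\in Q^2\mid\supp(y)\subset I\}.
\]
Taking $x'=x$ shows that $Q^4\subset R$, so (1) follows from \eqref{eq-levels}.

Let $k\in I$, with $x,i,x'$ as above. By \eqref{eq-star} for $x$, almost all of $Z_i$ lies in $Q^3$. Hence $\sum_{l\notin I}p_{il}=o(1)$, and \eqref{eq-profiles} gives $\sum_{l\notin I}p_{kl}=o(1)$. By \eqref{eq-star} for $x'$, almost all of $Z_k$ lies in $Q^2$, and $\mu(Z_k)=2+o(1)$. Therefore $\mu(Z_k\setminus R_k)=o(1)$, which proves (3).

Finally, let $x\in R_{ij}$, with signs chosen so that $a_x^+$ is in the class $i$. The set $M_{x,i}:=\{y\in N_x^+\cap R_i\mid x*y\in R_j\}$ satisfies (4).
\end{proof}

\section{Exact axes and the defect inequality}\label{sec-exact}

\subsection{Correction of the axes}

We keep the notation of Proposition \ref{prop-axes} and lift each $a_i$ to $V$.

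\begin{prop}\label{prop-exact}
There are vectors $e_i\in V$, $i\in I$, with $|e_i-a_i|=o(1)$, such that $R_{ij}$ lies on the line $L_{ij}$ spanned by $e_i$ and $e_j$ for all $i\ne j$.
\end{prop}

\begin{proof}
We may assume $R\neq\emptyset$. Add to our semidefinite form a positive definite form on $V$ whose value on each of the finitely many vectors $x\in Q$ and $a_i$ is at most $\eps$. In this proof we use the resulting inner product. Proposition \ref{prop-axes} (2) still holds, and two points of a tight line still have inner product of modulus $\frac12+o(1)$.

For a family $e=(e_i)_{i\in I}$, let $\rho(e)$ be the largest distance from a vector $x\in R_{ij}$ to $\K e_i+\K e_j$, over all $i\ne j$. Then $\rho_0:=\rho(a)=o(1)$. We claim that if
\begin{equation}\label{eq-induction}
\max_i|e_i-a_i|\le4\rho_0\quad\text{and}\quad\rho:=\rho(e)\le\rho_0,
\end{equation}
then there is a family $e'$ with $|e_i'-e_i|\le2\rho$ and $\rho(e')\le\rho/2$. Starting from $e=a$, we can then iterate without leaving the range \eqref{eq-induction}. The limit satisfies $\rho=0$, as required.

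To prove the claim, write each $x\in R_{ij}$ as
\[
x=\xi_i(x)e_i+\xi_j(x)e_j+h(x),\qquad h(x)\perp e_i,e_j.
\]
Then $|h(x)|\le\rho$, and both coefficients have modulus $1/\sqrt2+o(1)$. Define
\[
g_i:=\frac1{\mu(R_i)}\int_{R_i}\frac{h(y)}{\xi_i(y)}\,d\mu(y),\qquad e_i':=e_i+g_i.
\]
Clearly $|g_i|\le2\rho$.

Fix $x\in R_{ij}$. Let $y\in M_{x,i}$ have support $\{i,k\}$, where $k=k(y)$, and put $z:=x*y\in R_{jk}$. The three points are collinear in $\PP(V)$, so $x=\alpha y+\beta z$ with $\alpha,\beta=O(1)$. Expanding this relation gives
\begin{multline*}
h(x)-\alpha h(y)-\beta h(z)\\
=\big(\alpha\xi_i(y)-\xi_i(x)\big)e_i+\big(\beta\xi_j(z)-\xi_j(x)\big)e_j+\gamma_ye_k
\end{multline*}
for some scalar $\gamma_y$. The left-hand side is $O(\rho)$, and $e_i,e_j,e_k$ are nearly orthonormal. Hence all three coefficients on the right are $O(\rho)$. Solving for $\alpha$ and $\beta$, we find
\begin{equation}\label{eq-newton}
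h(x)=\xi_i(x)\frac{h(y)}{\xi_i(y)}+\xi_j(x)\frac{h(z)}{\xi_j(z)}+\gamma_ye_{k(y)}+O(\rho)e_i+O(\rho)e_j+O(\rho^2).
\end{equation}

We average \eqref{eq-newton} over $y\in M_{x,i}$. The point $y$ runs through almost all of $R_i$, and $z$ runs injectively through almost all of $R_j$. So the first two terms have mean $\xi_i(x)g_i+\xi_j(x)g_j+o(1)\rho$. For independent $y,y'\in M_{x,i}$, the event $k(y)=k(y')$ has probability $o(1)$ by Proposition \ref{prop-axes} (3). Therefore
\[
\big|\mathbb E[\gamma_ye_{k(y)}]\big|^2\le O(\rho^2)\,\mathbb E\big|\ip{e_{k(y)}}{e_{k(y')}}\big|=o(1)\rho^2.
\]
In the terms $O(\rho)e_i$ and $O(\rho)e_j$ we may replace $e$ by $e'$ at a cost of $O(\rho^2)$. Altogether,
\[
x=\big(\xi_i(x)+O(\rho)\big)e_i'+\big(\xi_j(x)+O(\rho)\big)e_j'+o(1)\rho.
\]
All estimates are uniform in the range \eqref{eq-induction}, so $\rho(e')\le\rho/2$.
\end{proof}

We return to the original form. Any four distinct vectors $e_i$ are nearly orthonormal modulo $F$. Hence the lines $L_{ij}$ are distinct and disjoint from $\PP(F)$, and $L_{ij}\cap R=R_{ij}$.

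\subsection{The points on a coordinate line}

\begin{lem}\label{lem-roots}
If $[e_i-\zeta e_j]$ and $[e_i-\zeta'e_j]$ belong to $R_{ij}$, then $\zeta'/\zeta$ is a root of unity.
\end{lem}

\begin{proof}
Fix $i$. Let $g\in\K^\times$ act on the points $[e_i-\xi e_k]$, with $k\ne i$ and $\xi\ne0$, by replacing $\xi$ with $g\xi$. The set $H:=\{g\mid gR_i\cap R_i\ne\emptyset\}$ is finite and contains $\zeta'/\zeta$. It suffices to show that $H$ is closed under multiplication.

Let $g\in H$, and choose $x=[e_i-\omega e_l]\in R_i$ with $x':=gx\in R_i$. For $y=[e_i-\xi e_k]\in M_{x,i}$ we have $x*y=[\omega e_l-\xi e_k]$. Both $x*M_{x,i}$ and $x'*M_{x',i}$ cover almost all of $R_l$. So for almost all $y\in R_i$ there is $y'\in M_{x',i}$ with $x*y=x'*y'$, and this equation means $y'=gy$. Thus every element of $H$ maps almost all of $R_i$ into $R_i$. The same then holds for a product of two elements of $H$, so the product lies in $H$.
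\end{proof}

For $R_{ij}\ne\emptyset$, put $m_{ij}:=|R_{ij}|$, $D_{ij}:=D(R_{ij})$ and
\[
X_{ij}:=m_{ij}\Big(3+\frac{\sigma_{L_{ij}}}{s_{L_{ij}}}\Big)-\frac\kappa2\,m_{ij}^2.
\]
If $R_{ij}=\emptyset$, we set all three numbers equal to zero.

\begin{lem}\label{lem-excess}
We have $X_{ij}\ge0$ and $D_{ij}^2\le X_{ij}+o(1)m_{ij}^2$. If $\K=\R$, then $m_{ij}\le2$.
\end{lem}

\begin{proof}
For $\K=\C$ this is Lemma \ref{lem-class}. For $\K=\R$, Lemma \ref{lem-roots} gives $m_{ij}\le2$. If $m_{ij}=1$, then $X_{ij}\ge\frac32$ and $D_{ij}^2=\frac12$. If $m_{ij}=2$, then $X_{ij}\ge0$, and the two points are $[e_i\pm\zeta e_j]$ with $|\zeta|=1+o(1)$. They are nearly orthogonal, so $D_{ij}=o(1)$ by \eqref{eq-D}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-defect}}

\begin{proof}
Put $c_1:=\eps^5(\eps/6)^4$ and $c:=c_1/20$. Assume $\Delta\le c$, and apply the preceding constructions with $\eta\le\min\{c/4,\eps/r\}$. Set
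\[
q:=|I|,\qquad b:=\mu(Q\setminus R),\qquad w_{ij}:=\theta m_{ij}.
\]
Sums without indices run over unordered pairs $\{i,j\}\subset I$.

For $x\in R_{ij}$, let $\sigma'(x)$ be the part of $\sigma(x)$ contributed by the lines through $x$ other than $L_{ij}$. The set $Q\setminus Q^0$ is disjoint from $R$, and $\sigma>\eps^5$ on it. Hence \eqref{eq-total} and Proposition \ref{prop-axes} (1) give
\begin{equation}\label{eq-budget}
r(\Delta+4\eta)\ge\frac\kappa2\sum w_{ij}^2+\theta^2\sum X_{ij}+\int_R\sigma'\,d\mu+c_1b.
\end{equation}
Every term on the right is nonnegative, and the left-hand side is at most $2cr$. So $b\le r/10$, and $R$ is nonempty.

Since $2\mu(R)=\sum_{i\in I}\mu(R_i)=(2+o(1))q$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq-CS}
\sum w_{ij}^2\ge\frac{2(r-b)^2}{q(q-1)}\ge2-o(1).
\end{equation}
Now \eqref{eq-budget} yields $2cr\ge1$, that is, $r\ge10/c_1$. In particular, $r\ge4$ and $1/r=o(1)$.

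We may assume from here on that $\Delta\le\kappa/(r-1)$. The left-hand side of \eqref{eq-budget} is then at most $\kappa+o(1)$. Comparing with \eqref{eq-CS} and using Lemma \ref{lem-excess}, we get
\begin{equation}\label{eq-small}
\sum w_{ij}^2=2+o(1),\qquad\theta^2\sum D_{ij}^2=o(1),\qquad\int_R\sigma'\,d\mu=o(1).
\end{equation}

\begin{claim}\label{claim-rank}
We have $q\le r$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-rank}]
For $x\in R$, define $\tilde x\in\K^I$ by $\tilde x_i=\ip x{e_i}$ if $i\in\supp(x)$, and $\tilde x_i=0$ otherwise. Give $\K^I$ the standard inner product, and put $\widetilde S:=\int_R\tilde x\tilde x^*\,d\mu$.

The diagonal entries of $\widetilde S$ are $1+o(1)$. For $i\ne j$, the definition of $D_{ij}$ gives
\[
\widetilde S_{ij}=\int_{R_{ij}}\ip x{e_i}\ip{e_j}x\,d\mu=\tfrac12w_{ij}\ip{e_j}{e_i}+O(\theta D_{ij}).
\]
By \eqref{eq-small}, the off-diagonal part has Hilbert--Schmidt norm $o(1)$. Hence $\widetilde S=\id+o(1)$ in operator norm. The operator $\widetilde G$ on $L^2(R,\mu)$ with kernel $\ip{\tilde x}{\tilde y}$ has the same nonzero eigenvalues as $\widetilde S$, so it has $q$ eigenvalues equal to $1+o(1)$.

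The operator $G$ with kernel $\ip xy$ has rank at most $r$. It is therefore enough to show that $\|G-\widetilde G\|=o(1)$. The kernel of $G-\widetilde G$ is $o(1)$ pointwise. We split it into two parts.

For fixed $x$, the points $y$ whose support meets $\supp(x)$ have measure at most $5$. By the Schur test, this part of the kernel has operator norm $o(1)$.

If the supports are disjoint, the kernel equals $\ip xy$, and the line $L=xy$ is not the coordinate line through $x$. For a fixed such $L$, the sum of $|\ip xy|^2$ over these points $y\in L$ is $O(\sigma_L/s_L)$. This follows from Lemma \ref{lem-line} (1) and (3) unless $L$ is a triple line. In that case $\ip xy=o(1)$, so Lemma \ref{lem-line} (4) bounds $\sigma_L$ below by an absolute positive constant. Thus the squared Hilbert--Schmidt norm of the second part is $O(\int_R\sigma'\,d\mu)$, which is $o(1)$ by \eqref{eq-small}.
\end{proof}

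We now fix $\eps$ small enough for all the arguments above, so that $c$ is an absolute constant. By Claim \ref{claim-rank} and \eqref{eq-CS},
\[
\frac\kappa2\sum w_{ij}^2\ge\frac{\kappa(r-b)^2}{r(r-1)}\ge\frac{\kappa r}{r-1}-\frac{2\kappa b}{r-1}.
\]
Since $r-1\ge9/c_1$, we have $2\kappa/(r-1)\le2c_1/3$. Hence \eqref{eq-budget} gives
\begin{equation}\label{eq-final}
r(\Delta+4\eta)\ge\frac{\kappa r}{r-1}+\theta^2\sum X_{ij}+\frac{c_1}3\,b.
\end{equation}
The number $\Delta$ does not depend on $\eta$. Letting $\eta\to0$ proves $\Delta\ge\kappa/(r-1)$.

\medskip
Suppose that equality holds and $F=0$. Take $\eta$ small in terms of $n$ and $r$. Since $b\in\theta\mathbb Z$, inequality \eqref{eq-final} forces $b=0$, so $P=R$. Since $\sum w_{ij}^2\in\theta^2\mathbb Z$, inequality \eqref{eq-budget} forces $\sum w_{ij}^2\le2r/(r-1)$. By \eqref{eq-CS} and its equality case, $q=r$ and all $m_{ij}$ have a common value $m$. The $e_i$ form a basis, because $P$ spans $V$.

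If $m<6/\kappa$, then $X_{ij}\ge3m-\frac\kappa2m^2\ge1$, contrary to \eqref{eq-final}. So $m\ge3$ if $\K=\C$, and $m=2$ if $\K=\R$.

Every point of $P$ has exactly two nonzero coordinates. Thus two points with disjoint supports span an ordinary line. It follows that $\nu(x)\le2m(r-2)+m$ if $m\ge3$, and $\nu(x)\le2m(r-2)+1$ if $m=2$. As $\theta=2/(m(r-1))$, both bounds read $\theta\nu(x)\le4-\kappa/(r-1)$. They must be equalities for all $x$. Hence no line joining $R_{ij}$ to $R_{jk}$, with $i,j,k$ distinct, is ordinary.

Write $R_{ij}=\{[e_i-\zeta e_j]\mid\zeta\in\Gamma_{ij}\}$, so that $\Gamma_{ji}=\Gamma_{ij}^{-1}$. The only possible third point on the line through $[e_i-\zeta e_j]$ and $[e_j-\zeta'e_k]$ is $[e_i-\zeta\zeta'e_k]$. Therefore $\Gamma_{ij}\Gamma_{jk}\subset\Gamma_{ik}$.

Fix $i_0\in I$ and rescale the basis so that $1\in\Gamma_{i_0j}$ for all $j\ne i_0$. The inclusions then show that every $\Gamma_{ij}$ contains $1$, and that all these sets coincide. Their common value is closed under multiplication and has $m$ elements, so it is the group of $m$-th roots of unity. Thus $P=\Dow_{r-1}(m)$ in this basis.
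\end{proof}

\section{Ordinary lines}\label{sec-main}

Let $d_0$ be an integer greater than $3/c$, where $c$ is the constant of Theorem \ref{thm-defect}.

\subsection{Proof of Theorem \ref{thm-degree}}

We first record the invariants of the Dowling configurations.

\begin{lem}\label{lem-Dowling}
For $m\ge2$, the set $\Dow_d(m)$ is semistable and has $m\binom{d+1}2$ points. Each point lies on $m\binom{d-1}2$ ordinary lines if $m\ge3$, and on $2\binom{d-1}2+1$ ordinary lines if $m=2$.
\end{lem}

\begin{proof}
Two points with disjoint supports span an ordinary line, and two points whose supports share exactly one index do not. A coordinate line is ordinary precisely when $m=2$. This gives the counts.

For the standard inner product, unit representatives of the $n$ points satisfy $\sum_xxx^*=\frac n{d+1}\id$. Taking the trace against the orthogonal projection onto a subspace $W$ shows that $\PP(W)$ contains at most $\frac n{d+1}\dim W$ of them.
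\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-degree}]
Let $V=\K^{d+1}$. Choose a proper subspace $F$ minimizing
\[
\frac{|P\setminus\PP(F)|}{\dim V/F}.
\]
The minimum is positive because $P$ spans. It equals $1/\theta$, and comparison with the zero subspace gives $1/\theta\le n/(d+1)$. For $W\supset F$, minimality gives $\theta|Q\setminus\PP(W)|\ge\dim V/W$. Hence $P$ is semistable modulo $F$.

By Theorem \ref{thm-defect}, either $\Delta>c>\kappa/d$, or $\Delta\ge\kappa/(r-1)\ge\kappa/d$. In both cases,
\[
\min_{x\in P}\nu(x)\le\frac1{|Q|}\sum_{x\in Q}\nu(x)=\frac{4-\Delta}\theta\le\frac{4d-\kappa}{d(d+1)}\,n.
\]
Since $\ord(x)=n-\nu(x)$, this is the required inequality.

If equality holds, then $\Delta=\kappa/d$. This forces $r=d+1$, so $F=0$, and Theorem \ref{thm-defect} identifies $P$. The converse follows from Lemma \ref{lem-Dowling}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-SG}]
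In a $\delta$-Sylvester--Gallai configuration, every point satisfies $\nu(x)\ge1+\delta(n-1)>\delta n$. Theorem \ref{thm-degree} therefore gives $\delta<\frac{4d-2}{d(d+1)}$. Conversely, for $\Dow_d(m)$ the ratio $(\nu(x)-1)/(n-1)$ tends to $\frac{4d-2}{d(d+1)}$ as $m\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-count}}

\begin{proof}
We apply Theorem \ref{thm-defect} with $F=0$ and $r=d+1$. By the definition of $\Delta$,
\begin{equation}\label{eq-t2}
2t_2(P)=\sum_{x\in P}\big(n-\nu(x)\big)=\frac{d-3+\Delta}{d+1}\,n^2.
\end{equation}
As before, $\Delta\ge\kappa/d$, and equality forces $P$ to be one of the stated Dowling configurations. These attain equality by Lemma \ref{lem-Dowling}.
\end{proof}

\begin{rem}\label{rem-small}
For every $d\ge3$, the same arguments give $\Delta\ge\min\{c,\kappa/d\}$. Thus $d-3$ can be replaced by $d-3+\min\{c,\kappa/d\}$ in the leading terms of \eqref{eq-known}, once the lower-order terms are dropped. So neither bound in \eqref{eq-known} is asymptotically sharp in any dimension $d\ge3$. For $t_2$ and $d=3$, this is already contained in \cite[Theorem 1.2]{KL26}.
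\end{rem}

We close with the example showing that $d_0\ge8$.

\begin{lem}\label{lem-E8}
The $120$ points of $\PP^7$ defined by the root system $E_8$ form a semistable set that violates all the inequalities in Theorems \ref{thm-degree} and \ref{thm-count}.
\end{lem}

\begin{proof}
The Weyl group acts irreducibly, so $\sum_xxx^*$ is scalar. Semistability over either field follows as in Lemma \ref{lem-Dowling}. Two nonproportional roots span a subsystem of type $A_1\times A_1$ if they are orthogonal, and of type $A_2$ otherwise. The roots orthogonal to a given root form a system of type $E_7$, which has $126$ roots. Hence every point satisfies
\[
\ord(x)=63<\frac{6\cdot5}{7\cdot8}\cdot120.
\]
Summing over $x$ gives the corresponding strict inequality for $t_2$.
\end{proof}

\end{document}
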